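\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\hypersetup{colorlinks}

\setlist[enumerate]{label=\textnormal{(\roman*)}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Hor}{\mathcal{H}}
\newcommand{\Ver}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}

\title{Horizontal-vertical walks are recurrent from every initial labeling}
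\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Give each vertex of the square lattice a label `H' or `V'. A walker switches the label under it with probability $q$, and then takes a symmetric step along the axis named by that label. Chan proved that this walk is recurrent for $q\in(\frac13,1]$ if the labels are independent and uniform, and for $q\in(\frac25,\frac23)$ if they are arbitrary. We prove his conjecture that it is recurrent for every $q\in(0,1]$ and every initial labeling. In the same generality, we show that the walk visits about $\pi n/\log n$ vertices in $n$ steps and that its scaling limit is Brownian motion. The proof also covers planar balanced excited random walks with any bounded cookie strength, which removes the smallness hypothesis from a recent recurrence theorem of Qin.
\end{abstract}

\maketitle

\section{Introduction}\label{secintro}

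An $\Hor$--$\Ver$ walk is specified by a number $q\in(0,1]$ and by an initial label, $\Hor$ or $\Ver$, at every vertex of $\Zb^2$. The walker starts at the origin. Before each step it switches the label of its current vertex with probability $q$. If the label then reads $\Hor$, it moves left or right with equal probabilities. If the label reads $\Ver$, it moves up or down with equal probabilities. The walk is \emph{recurrent} if it visits every vertex infinitely often.

This model was introduced by Chan, Greco, Levine and Li~\cite{CGLL} as a randomized rotor walk. For $q=\frac12$ it is the simple random walk. For small $q$, a vertex keeps its label for about $1/q$ visits, and the initial labels can be arranged to push the walker away from the origin. Chan~\cite{Cha} proved recurrence when $q$ is not too far from $\frac12$, and conjectured that no choice of $q>0$ and of labels can make the walk transient \cite[Conjecture~8.1]{Cha}. This paper proves that conjecture.

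\subsection{Main results}
We write $X_t$ for the position of the walker at time $t$.

\begin{theorem}\label{thmrec}
Let $q\in(0,1]$. For every initial labeling, the $\Hor$--$\Ver$ walk is recurrent a.s. Moreover, there are $C,\gamma>0$, depending only on $q$, such that for all $r\geq2$,
\[
\Pb[\,\text{the walk reaches distance $r$ from the origin before returning to it}\,]\ \leq\ \frac{C}{(\log r)^{\gamma}}.
\]
\end{theorem}

The range of $q$ cannot be enlarged, since there are transient labelings when $q=0$ \cite[Section~8.2]{Cha}. The main ingredient in the proof is a sharp estimate for the number of visited vertices. Its constant is the one found by Dvoretzky and Erd\H{o}s~\cite{DE} for the simple random walk.

\begin{theorem}\label{thmrange}
Let $q\in(0,1]$. Then, uniformly in the initial labeling,
\[
\frac{\log n}{n}\,\big|\{X_0,\ldots,X_{n-1}\}\big|\ \longrightarrow\ \pi\qquad\text{in }L^1.
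\]
\end{theorem}

We also identify the scaling limit. This was conjectured for independent uniform labels in \cite[Conjecture~8.3]{Cha}, up to the factor $\sqrt2$, which is needed because each step has length one.

\begin{theorem}\label{thmBM}
Let $q\in(0,1]$. For every initial labeling, $\big(\sqrt{2/n}\,X_{\lfloor nt\rfloor}\big)_{t\geq0}$ converges weakly in $D_{\Rb^2}[0,\infty)$ to standard Brownian motion in $\Rb^2$.
\end{theorem}

Our arguments use only that the steps are symmetric, and that the total horizontal bias which one vertex can supply is bounded. They therefore apply to balanced excited (or cookie) random walks as well.

\begin{theorem}\label{thmcookie}
Let $\alpha\in(0,1)$, and let $p(x,j)\in[0,1]$, for $x\in\Zb^2$ and $j\geq1$, satisfy
\begin{equation}\label{eqcookie}
\sup_{x\in\Zb^2}\ \sup_{m\geq1}\ \Big|\sum_{j=1}^m\big(p(x,j)-\alpha\big)\Big|\ <\ \infty .
\end{equation}
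Consider the walk whose $j$-th departure from $x$ is a symmetric horizontal step with probability $p(x,j)$, and a symmetric vertical step otherwise. This walk is recurrent a.s., and the limit in Theorem~\ref{thmrange} holds with $2\pi\sqrt{\alpha(1-\alpha)}$ in place of $\pi$.
\end{theorem}

The proof of Theorem~\ref{thmrec} has two parts. Both start from a martingale that consists of the potential kernel centered at a vertex $x$, the number of visits to $x$, and a correction that depends on the labels. For a given $x$, the correction can be as large as the main term.

In the first part we show that the correction is negligible for a typical visited vertex $x$ at the time of its first visit. We split the past into dyadic time intervals. A crude estimate for each interval loses a constant factor that depends on $q$. We win this factor back by showing that two consecutive pieces of the path are mostly far apart (Lemma~\ref{lemtwo}). An induction on scales then gives Theorem~\ref{thmrange}.

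In the second part we fix $x=0$ and split the plane into an inner and an outer region. In the inner region the correction telescopes, so it stays bounded for all time. In the outer region the range estimate shows that it accumulates slowly. An exponential submartingale combines the two facts. It shows that a walker at distance $r$ reaches the origin before distance $r^{O(1)}$ with probability bounded away from zero, whatever the current labels are.

\subsection{Comparison with previous works}
Chan~\cite{Cha} proved that a single walker is recurrent from every labeling when $q\in(\frac25,\frac23)$, and from almost every independent uniform labeling when $q\in(\frac13,1]$. For other $q$ he proved recurrence for a system of more than $|4q-2|/q$ walkers. To our knowledge these were the best available results for the model. The martingale of Lemma~\ref{lemmart} is his \cite[Definition~4.3]{Cha}, in a more general setting, and it goes back to Holroyd and Propp~\cite{HP}. A Brownian scaling limit was obtained in \cite{CGLL} for initial labels given by a uniform spanning tree.

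The work closest to ours in method is that of Qin~\cite{Qin}, who studies the walks of Theorem~\ref{thmcookie} with $\alpha=\frac12$. Suppose that, at every vertex, the positive parts of $2p(x,j)-1$ sum to at most $A$ and the negative parts to at most $B$. Qin proves recurrence when $A+B<1+\frac1{2\pi+1}$, and in some further examples. He bounds the expected range by $O(n/\log n)$ when $AB<1$. For the walk whose first departures are horizontal and whose later departures are uniform, he obtains the constant $\pi$, with almost sure convergence. Theorem~\ref{thmcookie} allows all finite $A$ and $B$.

Three ideas that we use appear in \cite{Qin}: summing the potential kernel over the visited set, bounding the anisotropic term by its Fourier multiplier, and applying a range bound on time blocks adapted to the distance from the origin. Qin controls the error at first visits by writing it as a symmetric quadratic form, and this identity applies to cookies of one sign. We replace it by Lemmas~\ref{lemtwo} and~\ref{lemerror}. The dyadic decomposition used there is the one from the Rademacher--Menshov inequality. Lemma~\ref{lemsausage} is a qualitative version, for neighborhoods of the path, of the sublinear range bound of Angel, Holmes and Ram\'irez~\cite{AHR}.

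\subsection{Related works}
Bou-Rabee and Peres~\cite{BP} recently proved that the rotor walk on $\Zb^2$ with independent uniform rotors is recurrent. That walk also has transient initial configurations \cite{FLP}, so the analogue of Theorem~\ref{thmrec} fails for it. Balanced excited random walks were introduced by Benjamini, Kozma and Schapira~\cite{BKS}; see \cite{PQ} for recent progress in three dimensions. For excited random walks on $\Zb$, a large enough total cookie strength does cause transience \cite{Zer}; see also the survey \cite{KZ}. Theorem~\ref{thmcookie} shows that there is no such threshold for balanced cookies in the plane.

\subsection{Outline}
Section~\ref{secprelim} defines the class of walks that we study and shows that their paths are sparse. Section~\ref{sechv} places the $\Hor$--$\Ver$ walk in this class and states the general forms of our results. Section~\ref{secmart} develops the martingale. Sections~\ref{secrange}, \ref{secrec} and~\ref{secBM} treat the range, recurrence and the scaling limit, respectively. Section~\ref{secconc} contains remarks and open questions. Numbered references to \cite{Cha} follow its arXiv version.

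\section{Preliminaries}\label{secprelim}

We write $e_1,e_2$ for the coordinate vectors, $|x|$ for the Euclidean norm and $\|x\|$ for the supremum norm. For an integer $s\geq0$ and a set $S\subseteq\Zb^2$, let
\[
Q(x,s):=\{y\in\Zb^2:\|y-x\|\leq s\},\qquad S^{+s}:=\bigcup_{x\in S}Q(x,s).
\]
All time intervals consist of integers.

\subsection{Balanced walks with bounded weights}
Fix $\alpha\in(0,1)$ and $\Gamma\geq0$. Constants denoted by $C$ depend only on $\alpha$ and $\Gamma$, and may change from line to line.

\begin{definition}\label{defwalk}
An \emph{$(\alpha,\Gamma)$-walk} is a process $(X_t,w_t,p_t)_{t\geq0}$, adapted to a filtration $(\Fc_t)_{t\geq 0}$, with $X_t\in\Zb^2$, \emph{weights} $w_t:\Zb^2\to[-\Gamma,\Gamma]$, and $p_t\in[0,1]$. We require that $X_0$ is deterministic and that, for all $t\geq 0$:
\begin{enumerate}
\item given $\Fc_t$, the step $X_{t+1}-X_t$ equals each of $\pm e_1$ with probability $p_t/2$, and each of $\pm e_2$ with probability $(1-p_t)/2$;
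\item $w_{t+1}(x)=w_t(x)$ for every $x\neq X_t$;
\item $\Eb[\,w_{t+1}(X_t)-w_t(X_t)\mid\Fc_t\,]=p_t-\alpha$.
\end{enumerate}
\end{definition}

Thus every preference for horizontal steps beyond the proportion $\alpha$ is charged to the weight of the current vertex, and the weights must stay bounded.

The class is invariant under translations, and also under \emph{restarting}. That is, let $\tau$ be a stopping time, and let $A\in\Fc_\tau$ be an event of positive probability on which $\tau$ is finite and $X_\tau$ is constant. Then $(X_{\tau+t},w_{\tau+t},p_{\tau+t})_{t\geq0}$ is an $(\alpha,\Gamma)$-walk under $\Pb[\,\cdot\mid A]$. Hence a bound on an expectation that holds for all $(\alpha,\Gamma)$-walks also holds for the walk after time $\tau$, conditionally on $\Fc_\tau$. We use this throughout.

By (i), both $X_t$ and $|X_t-X_0|^2-t$ are martingales. In particular, if $\tau$ is the exit time from a finite set, then
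\begin{equation}\label{eqexit}
\Eb[\tau]\ =\ \Eb\big[|X_\tau-X_0|^2\big]\ <\ \infty .
\end{equation}

For a time interval $I$, a vertex $x$ and a set $S\subseteq\Zb^2$, define
\begin{gather*}
R_I:=\{X_t:t\in I\},\qquad R_n:=R_{[0,n)},\qquad T_x:=\inf\{t\geq0:X_t=x\},\\
\ell_I(S):=|\{t\in I:X_t\in S\}|,\qquad \ell_I(x):=\ell_I(\{x\}).
\end{gather*}
The worst-case expected range and its density at dyadic times are
\[
u(n):=\sup\,\Eb|R_n|,\qquad \varphi_j:=2^{-j}u(2^j),
\]
where the supremum is over all $(\alpha,\Gamma)$-walks. The function $u$ is nondecreasing, and by restarting it is subadditive. So $1=\varphi_0\geq\varphi_1\geq\cdots$.

\subsection{The potential kernel}
For $h:\Zb^2\to\Rb$, put $\Delta_ih(x):=h(x+e_i)+h(x-e_i)-2h(x)$ and
\[
\Lc:=\frac{\alpha\Delta_1+(1-\alpha)\Delta_2}{2},\qquad D:=\frac{\Delta_1-\Delta_2}{2},\qquad \kappa:=2\pi\sqrt{\alpha(1-\alpha)} .
\]
Condition (i) gives
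\begin{equation}\label{eqdrift}
\Eb[\,h(X_{t+1})-h(X_t)\mid\Fc_t\,]\ =\ \Lc h(X_t)+(p_t-\alpha)\,Dh(X_t).
\end{equation}
We need the following standard facts about the random walk with generator $\Lc$.

\begin{theorem}[{\cite[Section~4.4, in particular Theorem~4.4.4]{LL}}]\label{thmkernel}
The potential kernel
\[
a(x):=\int_{[-\pi,\pi]^2}\frac{1-\cos(x\cdot\theta)}{\alpha(1-\cos\theta_1)+(1-\alpha)(1-\cos\theta_2)}\,\frac{d\theta}{(2\pi)^2}
\]
satisfies $\Lc a=\one_{\{0\}}$. There is a constant $c_\alpha$ such that, as $|x|\to\infty$,
\[
a(x)\ =\ \frac1\kappa\log\Big(\frac{x_1^2}{\alpha}+\frac{x_2^2}{1-\alpha}\Big)+c_\alpha+O(|x|^{-2}).
\]
\end{theorem}

The function $a$ is even and nonnegative, $a(0)=0$, and
\begin{equation}\label{eqa}
\big|a(x)-\kappa^{-1}\log(1+|x|^2)\big|\ \leq\ C\qquad(x\in\Zb^2).
\end{equation}
In particular, $a$ changes by at most $C$ along an edge. By Jensen's inequality, every $(\alpha,\Gamma)$-walk satisfies
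\begin{equation}\label{eqjensen}
\Eb[a(X_n-x)]\ \leq\ \kappa^{-1}\log\big(1+|X_0-x|^2+n\big)+C .
\end{equation}

Let $f:=Da$, which is an even function. For $\alpha=\frac12$, compare the next lemma with \cite[Lemma~2.1]{Qin}.

\begin{lemma}\label{lemf}
We have $|f(x)|\leq C/(1+|x|^2)$ for all $x$. For every finitely supported $g:\Zb^2\to\Rb$,
\[
\sum_x(f*g)(x)^2\ \leq\ C\sum_xg(x)^2 .
\]
\end{lemma}

\begin{proof}
The second differences of the logarithm in Theorem~\ref{thmkernel} are $O(|x|^{-2})$, and so are those of the remainder. This gives the first claim. Applying $D$ under the integral sign shows that $f$ is the sequence of Fourier coefficients of the even function
\[
\frac{(1-\cos\theta_1)-(1-\cos\theta_2)}{\alpha(1-\cos\theta_1)+(1-\alpha)(1-\cos\theta_2)} .
\]
Its absolute value is at most $1/\min\{\alpha,1-\alpha\}$, so the second claim follows from Parseval's identity.
\end{proof}

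\subsection{Neighborhoods of the path}
The goal of this subsection is to show that a thin neighborhood of the path has small area. Only condition (i) is used here.

\begin{lemma}\label{lemsausage}
For every $\eta>0$ there is $L$ such that, for all integers $s\geq1$ and $n\geq Ls^2$, every $(\alpha,\Gamma)$-walk satisfies
\[
\Eb\big|R_n^{+s}\big|\ \leq\ \eta n .
\]
In particular, $\varphi_j\to0$ as $j\to\infty$.
\end{lemma}

We first bound from below the probability of staying in a square.

\begin{lemma}\label{lemconfine}
For all integers $s\geq2$ and $n\geq0$,
\[
\Pb\big[\,\|X_t-X_0\|<s\text{ for all }t\leq n\,\big]\ \geq\ e^{-3n/s^2}.
\]
\end{lemma}

\begin{proof}
Assume that $X_0=0$. Let $\psi(x):=\cos(\frac{\pi x_1}{2s})\cos(\frac{\pi x_2}{2s})$ and $c:=\cos\frac{\pi}{2s}$. For both $i=1,2$ we have $\psi(x+e_i)+\psi(x-e_i)=2c\,\psi(x)$, so $c^{-t}\psi(X_t)$ is a martingale. It vanishes at the first time $\tau$ with $\|X_\tau\|=s$. Optional stopping at $\tau\wedge n$ gives $1\leq c^{-n}\,\Pb[\tau>n]$. Finally, $\cos y\geq e^{-y^2}$ on $[0,\frac\pi4]$, so $c\geq e^{-3/s^2}$.
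\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemsausage}]
Choose an integer $h\geq900/\eta$, and then an integer $m$ with $(1-e^{-3h})^m\leq\frac12$. Let $L:=4^mh$ and $s_i:=2^is$.

Call a vertex $x$ \emph{heavy} if some square $Q=Q(x,r)$ satisfies $\ell_{[0,2n)}(Q)\geq h|Q|/25$. There are finitely many heavy vertices; fix such a square for each of them. Go through these squares in order of decreasing size, and keep each one that is disjoint from those already kept. After the radii of the kept squares are tripled, they cover all heavy vertices. Hence the number of heavy vertices is at most $9\cdot(25/h)\cdot2n=450n/h$.

Now fix $x$, and let $\tau_0$ be the hitting time of $Q(x,s)$, so that $x\in R_n^{+s}$ exactly when $\tau_0<n$. On this event, for $i\geq1$ let $\tau_i$ be the first time after $\tau_0$ at which $\|X_t-x\|=s_i$. These times are finite a.s. by \eqref{eqexit}. The event $E_i:=\{\tau_{i+1}-\tau_i>hs_i^2\}$ belongs to $\Fc_{\tau_{i+1}}$, and Lemma~\ref{lemconfine} gives $\Pb[E_i\mid\Fc_{\tau_i}]\geq e^{-3h}$. So, given $\tau_0<n$, one of $E_1,\ldots,E_m$ occurs with probability at least $\frac12$.

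If $E_i$ occurs, then the walk is in $Q(x,2s_i)$ at all times in $[\tau_0,\tau_0+hs_i^2)$. This interval lies in $[0,2n)$ because $hs_m^2=Ls^2\leq n$. As $|Q(x,2s_i)|\leq25s_i^2$, the vertex $x$ is heavy. Therefore
\[
\Pb[x\in R_n^{+s}]\ \leq\ 2\,\Pb[x\text{ is heavy}].
\]
Summing over $x$ gives $\Eb|R_n^{+s}|\leq900n/h\leq\eta n$.
\end{proof}

\section{Horizontal-vertical walks}\label{sechv}

Consider an $\Hor$--$\Ver$ walk, with the filtration generated by the positions and the labels. Let $\sigma_t(x)$ be $1$ if $x$ is labeled $\Hor$ at time $t$, and $-1$ otherwise. Then the next step is horizontal with probability
\[
p_t=\frac12+\frac{1-2q}{2}\,\sigma_t(X_t),\qquad\text{while}\qquad
\Eb[\,\sigma_{t+1}(X_t)-\sigma_t(X_t)\mid\Fc_t\,]=-2q\,\sigma_t(X_t).
\]
Hence, for every initial labeling, Definition~\ref{defwalk} is satisfied with
\[
w_t:=\frac{2q-1}{4q}\,\sigma_t,\qquad \alpha=\frac12,\qquad \Gamma=\frac{|2q-1|}{4q},
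\]
and $\kappa=\pi$. The walk in Theorem~\ref{thmcookie} is an $(\alpha,\Gamma)$-walk too. Take $\Gamma$ to be the supremum in \eqref{eqcookie}, and
\[
w_t(x):=\sum_{j=1}^{\ell_{[0,t)}(x)}\big(p(x,j)-\alpha\big).
\]
Theorems~\ref{thmrec}--\ref{thmcookie} are therefore special cases of the next three statements.

\begin{theorem}\label{thmrecgen}
Every $(\alpha,\Gamma)$-walk is recurrent a.s. There are $C,\gamma>0$, depending only on $\alpha$ and $\Gamma$, such that for $r\geq2$ the walk reaches distance $r$ from $X_0$ before returning to $X_0$ with probability at most $C(\log r)^{-\gamma}$.
\end{theorem}

\begin{theorem}\label{thmrangegen}
We have $u(n)\leq Cn/\log n$ for all $n\geq2$. Moreover, uniformly over all $(\alpha,\Gamma)$-walks,
\[
\lim_{n\to\infty}\ \Eb\,\Big|\frac{\log n}{n}|R_n|-\kappa\Big|\ =\ 0 .
\]
\end{theorem}

\begin{theorem}\label{thmBMgen}
For every $(\alpha,\Gamma)$-walk, $(n^{-1/2}X_{\lfloor nt\rfloor})_{t\geq0}$ converges weakly in $D_{\Rb^2}[0,\infty)$ to Brownian motion with covariance matrix $\operatorname{diag}(\alpha,1-\alpha)$.
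\end{theorem}

\begin{remark}
Theorem~\ref{thmrec} also gives recurrence for the system of \cite{Cha} with any number of walkers, who share the labels and move in cyclic order. Indeed, by \cite[Lemma~2.4]{Cha}, when the instructions at the vertices are fixed, this system visits each vertex at least as often as it would if only the first walker moved.
\end{remark}

\section{Martingale method}\label{secmart}

\subsection{The martingale}
For a time interval $I=[s,t)$, define the \emph{correction}
\[
\Psi_I(x):=\sum_{y\in\Zb^2}f(x-y)\big(w_t(y)-w_s(y)\big).
\]
It is additive over adjacent intervals. The function $w_t-w_s$ is bounded by $2\Gamma$ and is supported on $R_I$. So Lemma~\ref{lemf} gives
\begin{align}
\sum_{x\in\Zb^2}\Psi_I(x)^2\ &\leq\ C|R_I|,\label{eqL2}\\
|\Psi_I(x)|\ &\leq\ C|R_I|/s^2\qquad\text{for all integers $s\geq1$ and all }x\notin R_I^{+s}.\label{eqfar}
\end{align}

\begin{lemma}\label{lemmart}
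For every $x\in\Zb^2$, the process
\[
M_t(x):=a(X_t-x)-\ell_{[0,t)}(x)-\Psi_{[0,t)}(x)
\]
is a martingale.
\end{lemma}

\begin{proof}
By \eqref{eqdrift} and Theorem~\ref{thmkernel}, the increment of $a(X_t-x)$ has conditional mean
\[
\one\{X_t=x\}+(p_t-\alpha)f(X_t-x).
\]
The first term is the increment of $\ell_{[0,t)}(x)$. By condition (ii), the increment of $\Psi_{[0,t)}(x)$ is $f(x-X_t)\big(w_{t+1}(X_t)-w_t(X_t)\big)$. By condition (iii) and the evenness of $f$, its conditional mean is the second term.
\end{proof}

\subsection{Time spent in a small set}

\begin{lemma}\label{lemocc}
For every finite set $S\subseteq\Zb^2$ and every $n\geq1$,
\[
\Eb[\ell_{[0,n)}(S)]\ \leq\ C\sqrt{n|S|}.
\]
\end{lemma}

\begin{proof}
We may assume that $X_0=0$, and that $|S|\leq n$, since the left side is at most $n$. Lemma~\ref{lemmart}, \eqref{eqa} and \eqref{eqjensen} give
\[
\Eb[\ell_{[0,n)}(x)]\ \leq\ \kappa^{-1}\log\Big(1+\frac{n}{1+|x|^2}\Big)+C+\Eb|\Psi_{[0,n)}(x)| .
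\]
The squares of the first term sum to at most $Cn$ over $\Zb^2$, by comparison with the finite integral $n\int_{\Rb^2}\log^2(1+|z|^{-2})\,dz$. The squares of the last term also sum to at most $Cn$, by \eqref{eqL2}. Now sum over $x\in S$, apply the Cauchy--Schwarz inequality, and use $|S|\leq\sqrt{n|S|}$.
\end{proof}

\subsection{First visits}
We next apply the martingale from the first visit to each vertex. The error in doing so is measured by
\[
\Ec(n):=\sup\,\Eb\sum_{x\in R_n}\big|\Psi_{[0,T_x)}(x)\big|,
\]
where the supremum is over all $(\alpha,\Gamma)$-walks.

\begin{lemma}\label{lemfirst}
For all $n\geq16$ and every $(\alpha,\Gamma)$-walk,
\[
\Big|\frac{\log n}{\kappa}\,\Eb|R_n|-n\Big|\ \leq\ \Ec(n)+C\,u(n)\log\log n+\frac{Cn}{\log n}.
\]
\end{lemma}

\begin{proof}
Optional stopping gives $\Eb[(M_n(x)-M_{T_x}(x))\one\{T_x<n\}]=0$, and on the event $T_x<n$ we have $M_{T_x}(x)=-\Psi_{[0,T_x)}(x)$. Sum over the finitely many $x$ that can be visited before time $n$. Since $\sum_{x\in R_n}\ell_{[0,n)}(x)=n$, we obtain
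\[
n\ =\ \Eb\sum_{x\in R_n}a(X_n-x)\ -\ \Eb\sum_{x\in R_n}\Psi_{[0,n)}(x)\ +\ \Eb\sum_{x\in R_n}\Psi_{[0,T_x)}(x).
\]
The third term is at most $\Ec(n)$ in absolute value. The second is at most $Cu(n)$ in absolute value, by \eqref{eqL2} and the Cauchy--Schwarz inequality.

It remains to estimate the first term. By \eqref{eqjensen}, applied to the walk restarted at $T_x$, it is at most $(\kappa^{-1}\log n+C)\,\Eb|R_n|$. For a lower bound, note that all but at most $Cn/(\log n)^2$ vertices $x$ satisfy $|X_n-x|\geq\sqrt n/\log n$. For these, \eqref{eqa} gives $a(X_n-x)\geq\kappa^{-1}\log n-C\log\log n$. For the others we use $a\geq0$. Thus
\[
\sum_{x\in R_n}a(X_n-x)\ \geq\ |R_n|\big(\kappa^{-1}\log n-C\log\log n\big)-\frac{Cn}{\log n},
\]
and the lemma follows.
\end{proof}

\section{Proof of Theorem~\ref{thmrangegen}}\label{secrange}

Let
\[
A_J:=\max_{0\leq j\leq J}\,(j+1)\varphi_j .
\]
We want to show that $A_J$ is bounded. By Lemma~\ref{lemfirst}, this will follow from the next estimate.

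\begin{lemma}\label{lemerror}
There is a sequence $\xi_J\to0$, depending only on $\alpha$ and $\Gamma$, such that
\[
\Ec(n)\ \leq\ \xi_J\,A_J\,n\qquad\text{whenever }2^J\leq n<2^{J+1}.
\]
\end{lemma}

The $L^2$ bound \eqref{eqL2} alone would give this with a constant in place of $\xi_J$. The gain comes from the next subsection.

\subsection{Two consecutive time intervals}

\begin{lemma}\label{lemtwo}
For every $\varepsilon>0$ there are integers $j_0>m\geq1$ such that, for all $j\geq j_0$ and $n=2^j$, every $(\alpha,\Gamma)$-walk satisfies
\[
\Eb\sum_{x\in R_{[n,2n)}}\big|\Psi_{[0,n)}(x)\big|\ \leq\ \varepsilon\,n\,\varphi_{j-m}.
\]
\end{lemma}

\begin{proof}
Let $\eta>0$, to be chosen at the end, and let $L$ be given by Lemma~\ref{lemsausage}. Choose $m\geq1$ with $2^m\geq32L$. For $j>m$ put
\[
k:=2^{j-m},\qquad s:=\lceil\sqrt{2k}\,\rceil,\qquad S:=R_n^{+s},\qquad S':=R_n^{+2s},\qquad R':=R_{[n,2n)} .
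\]
The sets $S$ and $S'$ are $\Fc_n$-measurable. We have $2k\leq s^2\leq8k$, so $L(2s)^2\leq n$ and hence $\Eb|S'|\leq\eta n$. Note also that $u(n)=n\varphi_j\leq n\varphi_{j-m}$.

\smallskip
\emph{Vertices in $S$.} We first show that little of $R'$ lies in $S$. Let $\theta_1$ be the first time $t\geq n$ with $X_t\in S$, and let $\theta_{i+1}$ be the first time $t\geq\theta_i+k$ with $X_t\in S$. Let $N$ be the number of $i$ with $\theta_i<2n$. The intervals $[\theta_i,\theta_i+k)$ with $i\leq N$ are disjoint, lie in $[n,3n)$, and contain every time in $[n,2n)$ at which the walk is in $S$. Restarting at each $\theta_i$ gives
\[
\Eb|R'\cap S|\ \leq\ u(k)\,\Eb[N].
\]
By Doob's inequality, given $\Fc_{\theta_i}$, the walk moves farther than $s$ from $X_{\theta_i}$ in the next $k$ steps with probability at most $k/s^2\leq\frac12$. If it does not, then it spends all of $[\theta_i,\theta_i+k)$ in $S'$. Using Lemma~\ref{lemocc} conditionally on $\Fc_n$, we get
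\[
\frac k2\,\Eb[N]\ \leq\ \Eb\big[\ell_{[n,3n)}(S')\big]\ \leq\ C\,\Eb\sqrt{n|S'|}\ \leq\ C\eta^{1/2}n .
\]
Therefore $\Eb|R'\cap S|\leq C\eta^{1/2}n\varphi_{j-m}$. The Cauchy--Schwarz inequality and \eqref{eqL2} now give
\begin{equation}\label{eqnearpart}
\Eb\sum_{x\in R'\cap S}\big|\Psi_{[0,n)}(x)\big|\ \leq\ \big(\Eb|R'\cap S|\big)^{1/2}\big(Cu(n)\big)^{1/2}\ \leq\ C\eta^{1/4}\,n\varphi_{j-m}.
\end{equation}

\smallskip
\emph{Vertices outside $S$.} For these, \eqref{eqfar} gives $|\Psi_{[0,n)}(x)|\leq C|R_n|/k$. Since $\Eb[\,|R'|\mid\Fc_n]\leq u(n)$,
\begin{equation}\label{eqfarpart}
\Eb\sum_{x\in R'\setminus S}\big|\Psi_{[0,n)}(x)\big|\ \leq\ \frac{C\,u(n)^2}{k}\ \leq\ C\,2^m\varphi_j\cdot n\varphi_{j-m}.
\end{equation}

The constants $C$ do not depend on $\eta$, $m$ or $j$. Choose $\eta$ so that $C\eta^{1/4}\leq\varepsilon/2$ in \eqref{eqnearpart}; this fixes $m$. Since $\varphi_j\to0$, we can then choose $j_0>m$ so that $C2^m\varphi_j\leq\varepsilon/2$ in \eqref{eqfarpart} for all $j\geq j_0$.
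\end{proof}

\subsection{Proof of Lemma~\ref{lemerror}}
For $0\leq j\leq J$, a \emph{pair of level $j$} consists of the intervals
\[
I=\big[\,2i\,2^j,\ (2i+1)2^j\big),\qquad I'=\big[(2i+1)2^j,\ (2i+2)2^j\big),
\]
where $i\geq0$ is an integer with $(2i+1)2^j<n$. There are at most $n/2^j$ pairs of level $j$. For every integer $t<n$, the binary expansion of $t$ shows that $[0,t)$ is the disjoint union of the intervals $I$ over all pairs $(I,I')$, of all levels, with $t\in I'$. By additivity of the correction,
\[
\sum_{x\in R_n}\big|\Psi_{[0,T_x)}(x)\big|\ \leq\ \sum_{j=0}^JZ_j,\qquad
Z_j:=\sum_{(I,I')\text{ of level }j}\ \ \sum_{x\in R_n:\ T_x\in I'}|\Psi_I(x)| .
\]

We bound $\Eb[Z_j]$ in two ways. First, each $x\in R_n$ occurs at most once in $Z_j$. So the Cauchy--Schwarz inequality and \eqref{eqL2} give
\begin{equation}\label{eqlow}
\Eb[Z_j]\ \leq\ u(n)^{1/2}\Big(C\,\frac{n}{2^j}\,u(2^j)\Big)^{1/2}\ \leq\ Cn\sqrt{\varphi_J\varphi_j}\ \leq\ \frac{CA_J\,n}{\sqrt{(J+1)(j+1)}},
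\end{equation}
where we used $u(n)\leq2u(2^J)\leq2n\varphi_J$.

Second, fix $\delta\in(0,1)$, and take $m$ and $j_0$ from Lemma~\ref{lemtwo} with $\varepsilon=\delta^2$. If $T_x\in I'$, then $x\in R_{I'}$. Applying Lemma~\ref{lemtwo} to the walk restarted at the left endpoint of each $I$, we get
\begin{equation}\label{eqhigh}
\Eb[Z_j]\ \leq\ \delta^2n\,\varphi_{j-m}\ \leq\ \frac{\delta^2A_J\,n}{j-m+1}\qquad(j_0\leq j\leq J).
\end{equation}

Suppose that $\delta J\geq\max\{j_0,2m\}$. By \eqref{eqlow}, the levels $j\leq\delta J$ contribute at most $C\sqrt\delta\,A_Jn$ in total. There are at most $J$ levels with $j>\delta J$, and they satisfy $j-m+1\geq\delta J/2$. By \eqref{eqhigh}, they contribute at most $2\delta A_Jn$ in total. Hence
\[
\Ec(n)\ \leq\ \big(C\sqrt\delta+2\delta\big)A_J\,n
\]
for all sufficiently large $J$, with $C$ independent of $\delta$. As $\delta$ is arbitrary, the lemma follows. \qed

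\subsection{Asymptotics of the range}

\begin{proof}[Proof of Theorem~\ref{thmrangegen}]
Apply Lemmas~\ref{lemfirst} and~\ref{lemerror} with $n=2^J$, and take the supremum over all walks. For large $J$ this gives
\[
\Big(\frac{J\log2}{\kappa}-C\log J\Big)\varphi_J\ \leq\ 1+\xi_JA_J+\frac CJ .
\]
Since $\log2>\frac12$ and $\xi_J\to0$, there is $J_0$ such that
\[
(J+1)\varphi_J\ \leq\ 4\kappa+\tfrac12A_J\qquad(J\geq J_0).
\]
For $j<J_0$ we have $(j+1)\varphi_j\leq J_0$. As $A_J$ is nondecreasing, it follows that $A_J\leq\max\{J_0,\,4\kappa+\frac12A_J\}$, and so $A_J\leq\max\{J_0,8\kappa\}$ for all $J$. This proves that $u(n)\leq Cn/\log n$.

Lemma~\ref{lemerror} now gives $\Ec(n)=o(n)$. Returning to Lemma~\ref{lemfirst}, we conclude that
\begin{equation}\label{eqmean}
\Eb|R_n|\ =\ (\kappa+o(1))\,\frac{n}{\log n}
\end{equation}
uniformly over all $(\alpha,\Gamma)$-walks. In particular, $u(n)$ has the same asymptotics.

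It remains to pass from the mean to $L^1$. Let $\nu_t:=\one\{X_t\notin R_t\}$, which is $\Fc_t$-measurable. Then $|R_k|=\sum_{t<k}\nu_t$ and $|R_k|^2\leq2\sum_{t<k}\nu_t|R_{[t,t+k)}|$. Hence $\Eb[|R_k|^2]\leq2u(k)^2$. Fix an integer $m\geq1$, and put $k:=\lceil n/m\rceil$ and $U_i:=|R_{[ik,(i+1)k)}|$. Then
\[
|R_n|\ \leq\ \sum_{i<m}U_i\ \leq\ m\,u(k)+\sum_{i<m}\big(U_i-\Eb[U_i\mid\Fc_{ik}]\big).
\]
The terms of the last sum are orthogonal, and each has second moment at most $2u(k)^2$. So $\Eb(|R_n|-mu(k))_+\leq\sqrt{2m}\,u(k)$. Writing $V_n:=\frac{\log n}{n}|R_n|-\kappa$, we get from \eqref{eqmean} that
\[
\Eb(V_n)_+\ \leq\ \kappa\sqrt{2/m}+o(1),\qquad \Eb[V_n]=o(1),
\]
uniformly over all walks. Since $m$ is arbitrary and $|V_n|=2(V_n)_+-V_n$, the theorem follows.
\end{proof}

\section{Proof of Theorem~\ref{thmrecgen}}\label{secrec}

Recurrence will follow by iterating the next proposition.

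\begin{proposition}\label{propreturn}
There are $b\geq2$, $c_0\in(0,1)$ and $K_0$, depending only on $\alpha$ and $\Gamma$, with the following property. If $K\geq K_0$, then every $(\alpha,\Gamma)$-walk with $a(X_0)\leq K$ visits the origin before it enters $\{x:a(x)\geq bK\}$ with probability at least $c_0$.
\end{proposition}

The range estimate enters through one lemma. It says that far from the origin the correction is small during the time that $a(X_t)$ needs to change by one.

\begin{lemma}\label{lemouter}
There is $C_1\geq1$ such that the following holds for all sufficiently large $K$. Suppose that $X_0=z$ with $a(z)>K$, and let
\[
\tau:=\min\{t:|a(X_t)-a(z)|\geq1\},\qquad W:=\sum_y|f(y)|\,|w_\tau(y)-w_0(y)| .
\]
Then $\tau<\infty$ a.s., and
\[
|a(X_\tau)-a(z)|+W\leq C_1,\qquad \Eb[W]\leq\frac{C_1}{K},\qquad \Eb\big[a(X_\tau)-a(z)-\Psi_{[0,\tau)}(0)\big]=0 .
\]
\end{lemma}

\begin{proof}
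Put $N:=1+|z|^2$. By \eqref{eqa}, we have $\log N\geq\kappa K/2$ for large $K$, and every $y\in R_\tau$ satisfies $N/C\leq1+|y|^2\leq CN$. Hence $|R_\tau|\leq CN$, and $\Eb[\tau]\leq CN$ by \eqref{eqexit}. Lemma~\ref{lemf} gives
\[
W\ \leq\ C|R_\tau|/N\ \leq\ C .
\]
Since $a$ changes by at most $C$ along an edge, the first claim follows.

Cover $[0,\tau)$ by the intervals $[iN,(i+1)N)$ with $iN<\tau$. The event $\{iN<\tau\}$ belongs to $\Fc_{iN}$, so restarting and Theorem~\ref{thmrangegen} give
\[
\Eb|R_\tau|\ \leq\ u(N)\sum_{i\geq0}\Pb[iN<\tau]\ \leq\ u(N)\Big(1+\frac{\Eb[\tau]}{N}\Big)\ \leq\ \frac{CN}{K}.
\]
This proves the second claim. Finally, the walk does not visit the origin before $\tau$, and $M_{t\wedge\tau}(0)$ is bounded. The third claim follows by optional stopping.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propreturn}]
Let $\Lambda:=\{y:a(y)\leq K\}$, and keep only the part of the correction that comes from $\Lambda$:
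\[
\Phi_t:=\sum_{y\in\Lambda}f(y)\big(w_t(y)-w_0(y)\big),\qquad Y_t:=a(X_t)-\Phi_t .
\]
By \eqref{eqa} and Lemma~\ref{lemf}, $\sum_{y\in\Lambda}|f(y)|\leq CK$ for $K\geq1$. So there is a constant $C_2$ such that
\begin{equation}\label{eqPhi}
|\Phi_t|\ \leq\ C_2K\qquad\text{for all }t\geq0 .
\end{equation}
Set $\lambda:=12C_1$, and let $K\geq\lambda C_1$ be large enough for Lemma~\ref{lemouter}.

Define stopping times by $\tau_0:=0$ and
\[
\tau_{i+1}:=\begin{cases}\tau_i+1&\text{if }X_{\tau_i}\in\Lambda,\\[2pt]
\min\{t>\tau_i:|a(X_t)-a(X_{\tau_i})|\geq1\}&\text{if }X_{\tau_i}\notin\Lambda.\end{cases}
\]
Write $G:=Y_{\tau_{i+1}}-Y_{\tau_i}$, and let $\Eb_i$ denote conditional expectation given $\Fc_{\tau_i}$. We claim that
\begin{equation}\label{eqsub}
\Eb_i\big[e^{-\lambda G/K}\big]\ \geq\ 1\qquad\text{on the event }X_{\tau_i}\neq0 .
\end{equation}

If $X_{\tau_i}\in\Lambda\setminus\{0\}$, then $G$ equals the increment of the martingale $M(0)$ over one step. So $\Eb_i[G]=0$, and \eqref{eqsub} follows from Jensen's inequality.

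If $X_{\tau_i}\notin\Lambda$, apply Lemma~\ref{lemouter} to the walk restarted at $\tau_i$. The quantity $G$ differs by at most $W$ from the increment of $a(X_t)$, whose absolute value is at least $1$. It also differs by at most $W$ from the variable with mean zero in that lemma. Hence
\[
|G|\leq C_1,\qquad \big|\Eb_i[G]\big|\leq\frac{C_1}{K},\qquad \Eb_i|G|\geq1-\frac{C_1}{K}\geq\frac12 ,
\]
and so $\Eb_i[G^2]\geq\frac14$. We have $|\lambda G/K|\leq1$, and $e^{-v}\geq1-v+v^2/3$ for $|v|\leq1$. Therefore
\[
\Eb_i\big[e^{-\lambda G/K}\big]\ \geq\ 1-\frac{\lambda C_1}{K^2}+\frac{\lambda^2}{12K^2}\ =\ 1,
\]
which proves \eqref{eqsub}.

Let $\iota$ be the first $i$ such that $X_{\tau_i}=0$ or $a(X_{\tau_i})\geq(C_2+2)K$. At all times $t<\tau_\iota$ we have $a(X_t)<(C_2+2)K+1$, so $\iota<\infty$ a.s. by \eqref{eqexit}. By \eqref{eqsub}, the process $\exp(-\lambda Y_{\tau_{i\wedge\iota}}/K)$ is a submartingale. By \eqref{eqPhi} and $a\geq0$, it is bounded by $e^{\lambda C_2}$. Its initial value is at least $e^{-\lambda}$, since $Y_0=a(X_0)\leq K$. If $X_{\tau_\iota}\neq0$, then $Y_{\tau_\iota}\geq2K$ by \eqref{eqPhi}. Optional stopping gives
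\[
e^{-\lambda}\ \leq\ e^{\lambda C_2}\,\Pb[X_{\tau_\iota}=0]+e^{-2\lambda}.
\]
The proposition follows with $b:=C_2+3$ and $c_0:=e^{-\lambda C_2}(e^{-\lambda}-e^{-2\lambda})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmrecgen}]
Enlarge $K_0$ so that $a$ changes by at most $K_0$ along every edge. Let $K\geq\max\{K_0,a(X_0)\}$, and let $\theta_j$ be the first time at which $a(X_t)\geq b(2b)^jK$. Then $\theta_j<\infty$ a.s., and $a(X_{\theta_j})\leq(2b)^{j+1}K$. Applying Proposition~\ref{propreturn} at time $0$ and at the times $\theta_0,\ldots,\theta_{j-1}$, we get
\begin{equation}\label{eqiterate}
\Pb[\theta_j<T_0]\ \leq\ (1-c_0)^{j+1}.
\end{equation}
Letting $j\to\infty$ shows that every $(\alpha,\Gamma)$-walk visits the origin a.s. By translation and restarting, for every vertex $x$ and every time $t$, the walk a.s. visits $x$ after time $t$. This is recurrence.

For the quantitative bound, assume that $X_0=0$, and apply \eqref{eqiterate} with $K=K_0$ to the walk restarted at time $1$. By \eqref{eqa}, $|X_t|\geq r$ implies $a(X_t)\geq\frac2\kappa\log r-C$. For large $r$, take the largest $j$ with $b(2b)^jK_0\leq\frac2\kappa\log r-C$. Then \eqref{eqiterate} gives the bound $C(\log r)^{-\gamma}$, with $\gamma:=-\log(1-c_0)/\log(2b)$. Bounded values of $r$ are covered by increasing $C$.
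\end{proof}

\section{Proof of Theorem~\ref{thmBMgen}}\label{secBM}

By conditions (ii) and (iii), the process
\[
\sum_x\big(w_n(x)-w_0(x)\big)\ -\ \sum_{t<n}(p_t-\alpha)
\]
is a martingale that starts at $0$ and has increments bounded by $2\Gamma+1$. The first sum is at most $2\Gamma|R_n|$ in absolute value. Since $u(n)=o(n)$,
\[
\Eb\,\Big|\sum_{t<n}p_t-\alpha n\Big|\ \leq\ 2\Gamma u(n)+(2\Gamma+1)\sqrt n\ =\ o(n).
\]
Given $\Fc_t$, the next step has mean zero and covariance matrix $\operatorname{diag}(p_t,1-p_t)$. So the martingales $n^{-1/2}(X_{\lfloor nt\rfloor}-X_0)$ have jumps of size $n^{-1/2}$, and for each $t$ their predictable quadratic covariations converge in probability to $t\operatorname{diag}(\alpha,1-\alpha)$. By the martingale functional central limit theorem \cite[Theorem~7.1.4]{EK}, these two properties imply the stated convergence. \qed

\section{Concluding remarks}\label{secconc}

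\subsection{Other random walks with local memory}
Let $P$ be an irreducible transition matrix on $\{\pm e_1,\pm e_2\}$ with $P(d,e)=P(d,-e)$ for all $d,e$. Place a rotor at each vertex. At each step, the walker updates the current rotor according to $P$ and moves in the new direction. Put $h(d):=2P(d,e_1)$, and let $\alpha$ be the stationary mean of $h$. This is the stationary probability of $\{\pm e_1\}$, so $\alpha\in(0,1)$. By irreducibility, the equation $Pv-v=h-\alpha$ has a solution $v$. Taking $w_t(x)$ to be the value of $v$ at the rotor of $x$ shows that this is an $(\alpha,\Gamma)$-walk with $\Gamma=\max|v|$. So Theorems~\ref{thmrecgen}--\ref{thmBMgen} hold for it, from every initial rotor configuration. This includes the $\Hor$--$\Ver$ walk in which the two labels switch with different positive probabilities.

\subsection{The hypotheses}
Condition (i) alone does not imply recurrence, even if $\frac13\leq p_t\leq\frac23$. The Markov chain that steps horizontally with probability $\frac23$ where $|x_1|<|x_2|$, and with probability $\frac13$ elsewhere, is transient \cite[Section~6.1]{KP}.

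Our proof also needs $0<\alpha<1$. It says nothing about the walk of \cite{BKS,AHR} whose first departure from each vertex is vertical and whose later departures are all horizontal. Theorem~\ref{thmcookie} does give recurrence if the later departures are vertical with any fixed positive probability less than one.

\subsection{The escape exponent}
For the simple random walk, the probability in Theorem~\ref{thmrec} has order $1/\log r$. The exponent $\gamma$ that our proof gives is not explicit, and we have not tried to optimize it.

\begin{problem}
Determine the supremum $\gamma(q)$ of the exponents for which the bound in Theorem~\ref{thmrec} holds for all initial labelings. Does $\gamma(q)$ tend to $0$ as $q\to0$?
\end{problem}

\subsection{Stationarity and $p$-rotor walks}
Two other questions from \cite{Cha} are not addressed here. One is the convergence of the labels, as seen from the walker, to those of a uniform spanning tree \cite[Problem~8.2]{Cha}. Our argument uses no information about the law of the labels. The other is the recurrence of $p$-rotor walks with $p\neq\frac12$ \cite[Conjecture~8.4]{Cha}. Those walks are not martingales, and their correction involves first differences of $a$, for which Lemma~\ref{lemf} fails.

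\end{document}
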